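\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\title{Rational homotopy invariance of configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
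\begin{document}

\begin{abstract}
We prove that homotopy equivalent closed orientable smooth manifolds of dimension at least four have configuration spaces of the same rational homotopy type, whatever their fundamental group. We also show that the rational homotopy type of the manifold does not determine that of its configuration spaces. Both results rest on an explicit formula for the Whitehead torsion of a homotopy transfer.
\end{abstract}

\maketitle

\section{Introduction}

The configuration space $\Conf_k(M)$ of a manifold $M$ consists of the $k$-tuples of distinct points of $M$. It is an old question how much of this space is determined by the homotopy type of $M$, when $M$ is closed. Longoni and Salvatore \cite{LS} found homotopy equivalent lens spaces whose configuration spaces are told apart by a Massey product on the universal cover. The algebraic form of the question concerns the rational, or real, homotopy type of $\Conf_k(M)$ itself, by which we mean its algebra of differential forms up to quasi-isomorphism. Campos and Willwacher \cite{CW} and Idrissi \cite{I} proved that for $M$ smooth, simply connected and of dimension at least four, the real homotopy type of $M$ determines that of $\Conf_k(M)$. The model of \cite{CW} exists for every closed oriented $M$, and depends on a function on graphs. The values on trees record the real homotopy type of $M$. If $H^1(M)\neq 0$ there are also contributions from graphs with one loop, and to our knowledge it has remained open whether these affect $\Conf_k(M)$, and whether they are homotopy invariant. They are known to enter string topology \cite{NW1}, where Whitehead torsion appears as well \cite{NS}. For the related homotopy Frobenius structures see \cite{NW2}.

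In this paper we answer both questions. We prove that the rational homotopy type of $\Conf_k(M)$ is a homotopy invariant of the closed orientable smooth manifold $M$, for every $k$ and \emph{every} fundamental group, provided $\dim M\geq 4$ (Theorem \ref{thm:main}). In particular, so are the rational cohomology ring and its Massey products. On the other hand, the theorem of \cite{CW} and \cite{I} is false without an assumption on the fundamental group. In each dimension $n\geq3$ we exhibit a torus bundle over the circle which has the rational homotopy type of $S^1\times S^{n-1}$, while for no $k\geq 2$ do the two configuration spaces have the same real homotopy type (Theorem \ref{thm:counter}). Our invariance theorem does not cover dimension three or non-orientable manifolds.

The method comes from Gran\aa ker's work on strong homotopy properads \cite{G}. There, a structure is transferred along maps $i$ and $p$ of which one only assumes that $ip-\Id=dh+hd$. The result is a sum over trees with $h$ on the edges, and the terms produced by $\Id$ cancel in pairs. We need this sum only for chains and binary trees of products, where it agrees with the classical formulae, cf.~\cite{Gu}, \cite{Me}. The additional step is to close the chain into a cycle, and to carry out the same cancellation under a trace. We find that the sum over cycles is the torsion of the transferred morphism (Theorem \ref{thm:torsion}). The absence of side conditions matters here, since it lets us deform the transfer onto cohomology into a local one. That a one-loop term should be a torsion goes back to Schwarz \cite{Sc}, and the use of surgery to prove such an equality to Cheeger \cite{Ch} and M\"uller \cite{Mu}. Homotopy invariance then follows since torsion-free nilpotent groups have trivial Whitehead group.

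All manifolds are smooth, and $\Omega$ denotes the de Rham algebra. Cohomology has real coefficients unless otherwise stated. Differentials have degree $+1$, commutators are graded, and $\str$ is the supertrace. Two commutative dg algebras are \emph{equivalent} if they are joined by a chain of quasi-isomorphisms. The rational homotopy type of a space is the equivalence class of its algebra of rational polynomial forms \cite{Su}.

Section 2 contains the background. In 2.1 and 2.2 we set up traces and transfer. In 2.3--2.5 we recall the graph model of \cite{CW}, with proofs, as we use smooth forms instead of semi-algebraic ones. In 3.1 we prove the torsion formula, and in 3.2 we show that it accounts for all graphs with loops. Invariance is proved over $\R$ in 3.3 and over $\Q$ in 3.4. Section 3.5 contains the counterexamples.

\section{Propagators, graphs and configuration spaces}

\subsection{Kernels and traces}\hspace{1pt}

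Let $M$ be a closed oriented Riemannian manifold of dimension $n\geq 3$. We denote by $M[m]$ the compactification of $\Conf_m(M)$ of \cite{AS}. It is a manifold with corners, with a codimension one face for each set of at least two colliding points. The boundary of $M[2]$ is the unit sphere bundle $UM$. The metric determines, by a local formula, an angular form $\eta\in\Omega^{n-1}(UM)$. It has fibre integral $1$, the form $d\eta$ is pulled back from $M$, and the antipodal map multiplies $\eta$ by $(-1)^n$.

The following vanishing argument is due to Kontsevich \cite{K}.

\begin{lemma}\label{lem:faces}
Consider an oriented vector bundle of rank $n$ over a base of dimension less than $2n-2$, and an $(n-1)$-form $\eta$ on its sphere bundle which the antipodal map multiplies by $(-1)^n$. Let $\Gamma$ be a graph with $v\geq 2$ vertices, each edge joining distinct vertices. On the bundle of configurations of the vertices in the fibres, modulo translations and dilations, take the product of the pullbacks of $\eta$ along the edges. Its fibre integral is zero unless $\Gamma$ is a single edge.
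\end{lemma}
\begin{proof}
If all valences are at least three, the integral has degree at least
$$
\tfrac32(n-1)v-(nv-n-1)\geq 2n-2,
$$
and vanishes. For $v=2$ this leaves the integrands $1$ and $\eta^2$. The first has too small a degree. The second is zero for $n$ even, and for $n$ odd it is preserved by the antipodal map, which reverses orientation. Let $v\geq3$. If some vertex has at most one neighbour, the integrand is pulled back from a bundle of smaller fibre dimension. If a vertex $y$ has exactly two edges, leading to $x\neq z$, the involution $y\mapsto x+z-y$ changes the sign of the integral.
\end{proof}

\begin{definition}
A \emph{kernel} is a form $\kappa$ on $M[2]$. It is \emph{smooth} if it is pulled back from $M\times M$, and \emph{regular} if its restriction to $UM$ is pulled back from $M$. A \emph{propagator} is an $(n-1)$-form $h$ on $M[2]$ whose restriction to $UM$ is $\pm\eta$ plus a form pulled back from $M$.
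\end{definition}

We identify $\kappa$ with the operator $\alpha\mapsto\pm\int_y\kappa(x,y)\alpha(y)$ on $\Omega(M)$, and give it the degree of this operator. Write $\kappa^\circ$ for the exterior derivative of the form $\kappa$. The signs are fixed so that Stokes' formula reads $[d,\kappa]=\kappa^\circ$ for regular kernels and $[d,h]=h^\circ-\Id$ for propagators. The inclusion of smooth kernels in regular ones is a quasi-isomorphism. Indeed, both complexes surject onto $\Omega(M)$, and $H(M\times M,M)=H(M[2],UM)$.

\begin{definition}
A \emph{word} $W$ is a formal product of multiplications by forms, regular kernels, and copies of one propagator $h$. If $W$ contains $m\geq2$ kernels, we place its factors around a cycle with $m$ vertices and let $\Str W$ be the integral over $M[m]$. If its only kernel is regular, we integrate over the diagonal. The sign is the one which gives the supertrace when the kernels are smooth. For the remaining words $\Str W=0$.
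\end{definition}

Clearly $\Str$ is graded cyclic. By Fubini's theorem it is the ordinary supertrace on any word containing a smooth kernel of finite rank.

\begin{lemma}\label{lem:trace}
If $W$ contains a regular kernel or at least two kernels, then $\Str[d,W]=0$, where $[d,W]$ is expanded by the Leibniz rule.
\end{lemma}
\begin{proof}
Apply Stokes' formula. On a face of $M[m]$, a kernel joining two colliding points restricts to a multiple of $\eta$ plus a form from $M$. By Lemma \ref{lem:faces}, a term contributes only if just two points collide and there is exactly one factor $\eta$. These contributions are the terms in which an $h$ is replaced by $-\Id$. The only case to check against our convention is $W=h\alpha h\beta$. There the two contributions cancel, as $\alpha$ and $\beta$ commute.
\end{proof}

\subsection{Transfer data}\hspace{1pt}

\begin{definition}
A \emph{transfer datum} $(C,i,p,h)$ consists of a finite dimensional complex $(C,\partial)$, an injective quasi-isomorphism $i:C\ra\Omega(M)$, a chain map $p:\Omega(M)\ra C$ given by integration against smooth forms, and a propagator $h$, such that
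$$
ip-\Id=[d,h].
$$
For $M$ connected, the datum is \emph{symmetric} if $C=H=H(M)$, $i$ induces the identity, $p$ is adjoint to $i$ and $h$ is self-adjoint for the Poincar\'e pairings, and $hi=0$.
\end{definition}

A kernel is self-adjoint when exchanging the two points multiplies it by $(-1)^n$.

\begin{example}
Extend $\pm\eta$ to a tubular neighbourhood and multiply by a cut-off function. This gives a propagator $h_0$ for which $T=h_0^\circ$ is smooth, being a Thom form of the diagonal. Any choice of representatives $i:H\ra\Omega(M)$ now extends to a symmetric datum, cf.~\cite{CM}. Indeed, the kernel of $ip$ is cohomologous to $T$, so we may correct $h_0$ by a smooth kernel. We then average with the adjoint, and multiply by $\Id-ip$ on both sides.
\end{example}

Let $Q=\R\oplus J$ be a finite dimensional algebra, with $J$ a nilpotent ideal, and let $\fg\subset J$ be a Lie subalgebra. We put
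$$
G=\exp\fg\subset 1+J,\qquad \bar Q=J/([Q,Q]+\fg).
$$
Let $A\in\Omega^1(M)\otimes\fg$ be \emph{flat}, that is, $d_A=d+A$ is a differential on the right $Q$-module $\Omega(M)\otimes Q$. Given a transfer datum we set
\begin{gather*}
\theta=\sum_{m\geq0}A(hA)^m,\qquad R=\Id+h\theta=(\Id-hA)^{-1},\\
\partial_A=\partial+p\theta i,\qquad i_A=Ri,\qquad p_A=p(\Id+\theta h),\qquad h_A=Rh.
\end{gather*}

\begin{lemma}\label{lem:transfer}
As identities between sums of words,
$$
[d,\theta]=-\theta ip\theta,\qquad d_AR=R(d+ip\theta),\qquad [d_A,h_A]=i_Ap_A-\Id.
$$
Moreover, $C_A=(C\otimes Q,\partial_A)$ is a complex, and $i_A:C_A\ra(\Omega(M)\otimes Q,d_A)$ is an injective quasi-isomorphism.
\end{lemma}
\begin{proof}
The first identity is the cancellation in the proof of \cite[Theorem 1]{G}. Each term of $[d,A(hA)^m]$ in which an $h$ becomes $-\Id$ cancels the term of $[d,A(hA)^{m-1}]$ in which the corresponding $A$ becomes $-A^2$. Next, as $AR=\theta$,
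$$
d_AR=Rd+(ip-\Id)\theta+h\theta ip\theta+\theta=R(d+ip\theta),
$$
and so $[d_A,h_A]=R(ip-\Id+ip\theta h+hA)=i_Ap_A-\Id$. The second identity gives $d_Ai_A=i_A\partial_A$, and $\partial_A^2=0$ since $i_A$ is injective. Filtering by powers of $J$ shows that $i_A$ is a quasi-isomorphism.
\end{proof}

\subsection{Decorated graphs}\hspace{1pt}

For the rest of Section 2, $M$ is connected and has a symmetric datum. The constructions are those of \cite{CW}.

\begin{definition}
Let $S$ be a finite set. An \emph{$S$-graph} has $S$ as its set of \emph{external} vertices, $V$ unlabeled \emph{internal} vertices, $E$ edges, each joining distinct vertices, and $m$ legs, decorated linearly by elements $\alpha$ of $H^{>0}$. The \emph{valence} of a vertex counts both edges and legs.
\end{definition}

An $S$-graph is a formal symbol for the integral, over the internal vertices, of a product of one form $h$ for each edge and one form $i(\alpha)$ for each leg. Accordingly, it has degree $(n-1)E-nV+\sum|\alpha|$, reorderings produce Koszul signs, and reversing an edge produces $(-1)^n$. The $S$-graphs span a commutative dg algebra $\tilde\cG(S)$, with product given by gluing along $S$. The differential is the formal version of $[d,h]=ip-\Id$, and has two parts. An edge may be \emph{cut} into two legs, decorated by the diagonal class in $H\otimes H$, a leg decorated by $1$ being erased. An edge with an internal end may be \emph{contracted}, the result being zero if another edge is parallel to it.

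By Stokes' formula and Lemma \ref{lem:faces}, carrying out the integrals defines a morphism of dg algebras $I:\tilde\cG(S)\ra\Omega(\Conf_S(M))$, natural for injections of $S$. In particular we have an augmentation $Z_M$ of the algebra $\cV=\tilde\cG(\emptyset)$, which is free on the connected graphs. Note that $\cV$ depends only on $H$, with its unit and pairing.

\begin{definition}
For an augmentation $Z:\cV\ra\R$ we put $\cG_Z(S)=\tilde\cG(S)\otimes_\cV\R$. It is spanned by the graphs in which each component meets $S$. The \emph{weight} of such a graph is $3(E-V)+m$.
\end{definition}

A tree with at most two legs and more than one vertex has an end vertex with at most one leg. As $hi=0$, $Z_M$ vanishes on such trees. Call an edge \emph{terminal} if it has an internal end with no other edge and at most one leg. Cutting a terminal edge, and applying $Z_M$ to the detached vertex, cancels against contracting it. All other non-zero cuts lower the weight. Hence, the differential of $\cG_{Z_M}(S)$ is the sum of terms of lower weight and of $d_0$, the contraction of the non-terminal edges.

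\begin{example}
Let $S$ be a point. Then $i:H\ra\cG_{Z_M}(S)$ attaches a leg, and $p=pI$. The operator $h$ makes the external vertex internal and joins it by an edge to a new external vertex. The identity $ip-\Id=[d,h]$ holds by the definition of $d$. If $\gamma_1,\ldots,\gamma_m$ are trees in $\cG_{Z_M}(S)$, then $\Str(h\gamma_1\cdots h\gamma_m)$ denotes a graph with one loop in $\cV$, which is zero for $m=1$.
\end{example}

\subsection{A lemma on valences}\hspace{1pt}

We call a graph \emph{stable} if its internal vertices have valence at least three. The next argument is standard, cf.~\cite{W}.

\begin{lemma}\label{lem:stable}
The inclusion of the stable graphs is a quasi-isomorphism for $d_0$, both in $\cG_{Z_M}(S)$ and in the span of the connected $\emptyset$-graphs with $g\geq1$ loops and $m$ legs, if $(g,m)\neq(1,0)$.
\end{lemma}
\begin{proof}
Erasing the bivalent internal vertices of a graph gives its \emph{core}. Filter by the number of internal vertices of valence at least three. The associated graded differential preserves the core. For a given core we get the coinvariants, under a finite group, of a tensor product with one factor for each edge and each leg of the core. A factor has one generator for each number $j$ of inserted bivalent vertices, and the contractions lowering $j$ have alternating signs.

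For an edge ending in a univalent internal vertex there are $j$ contractions, and the factor is acyclic. For another edge, or for a leg, there are $j+1$, respectively $j-1$, contractions when $j\geq1$. The generators with $j\geq1$ then span an acyclic direct summand. If the edge joins a vertex to itself, this is the whole factor. Only the stable graphs remain.
\end{proof}

\subsection{The graph model}\hspace{1pt}

\begin{proposition}[Campos--Willwacher]\label{prop:model}
The morphism $I:\cG_{Z_M}(S)\ra\Omega(\Conf_S(M))$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
We use induction, the case $S=\emptyset$ being trivial. Let $S'=S\sqcup\{0\}$. Consider the subcomplex
$$
\cS=\cG_{Z_M}(S)\otimes(H\oplus\R^S)\subset\cG_{Z_M}(S'),
$$
in which the vertex $0$ carries nothing, a single leg, or a single edge leading to $S$. We claim that the quotient is acyclic. By the weight filtration and Lemma \ref{lem:stable} it is enough to consider $d_0$ and stable graphs. The quotient is then $U\oplus U'$, where in $U$ the vertex $0$ carries only an edge to an internal vertex, and in $U'$ it has valence at least two. The component $U\ra U'$ of $d_0$ contracts that edge and is bijective. Thus the quotient is $U\oplus d_0U$, which is acyclic.

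By induction, $\cS\ra\Omega(\Conf_S(M))\otimes(H\oplus\R^S)$ is a quasi-isomorphism. By the Mayer--Vietoris argument, the further map to $\Omega(\Conf_{S'}(M))$ is one if it is so on each fibre of $\Conf_{S'}(M)\ra\Conf_S(M)$. On the fibre $M\smallsetminus\{x_a\}_{a\in S}$ we have the forms $i(H)$ and $h(x_a,\cdot)$. The latter all have the same differential, a generator of $i(H^n)$, and $h(x_a,\cdot)$ has residue $\pm1$ at $x_a$ and none elsewhere. These forms compute the cohomology of the fibre, by the exact sequence of the pair $(M,M\smallsetminus\{x_a\})$.
\end{proof}

Two augmentations are \emph{homotopic} if they are the values at $t=0$ and $t=1$ of a morphism $\cV\ra\R[t,dt]$.

\begin{lemma}\label{lem:homotopy}
If $Z$ and $Z'$ are homotopic, there are isomorphisms of dg algebras $\cG_Z(S)\cong\cG_{Z'}(S)$, natural in $S$, which fix the graphs without edges.
\end{lemma}
\begin{proof}
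The differential of $\tilde\cG(S)\otimes_\cV\R[t,dt]$ has the form $d(t)+dt\,(\partial_t+\xi(t))$, where $\xi(t)$ is a derivation lowering the number of edges. Its square is zero, so the flow of $-\xi(t)$, which is polynomial in $t$, intertwines $d(0)$ and $d(t)$.
\end{proof}

\section{Torsion and invariance}

\subsection{The torsion of a transfer}\hspace{1pt}

For an invertible matrix $U$ over $Q$, with reduction $U_0$ modulo $J$, put $\ell(U)=\tr\log(U_0^{-1}U)\in\bar Q$. By the Campbell--Hausdorff formula this is a homomorphism $K_1(Q)\ra\bar Q$. It vanishes on real matrices and on $G$. For a homotopy equivalence $F$ of finite based free complexes, $\ell(F)$ denotes $\ell$ of the Whitehead torsion \cite{Mi1}. It is homotopy invariant and additive under composition. We choose the sign so that $\ell(F)=\str\log F$ if $F$ is the identity modulo $J$.

Let $K$ be a smooth triangulation of $M$, and $C(K;A)$ the complex of simplicial cochains with coefficients in the local system defined by $A$. It is based by choosing a vertex in each simplex. Parallel transport to this vertex, followed by integration, is a quasi-isomorphism $\int_A:(\Omega(M)\otimes Q,d_A)\ra C(K;A)$.

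\begin{definition}
The \emph{one-loop sum} of a transfer datum is
$$
w(A)=\sum_{m\geq2}\frac1m\Str(hA)^m\in\bar Q.
$$
\end{definition}

\begin{thm}\label{thm:torsion}
For every transfer datum on $M$ and every flat $A$, we have $\ell(\int_Ai_A)=w(A)$.
\end{thm}
\begin{proof}
Let $\rho=\ell(\int_Ai_A)-w(A)$. It does not depend on $K$, by the combinatorial invariance of torsion \cite{Mi1}.

We use the following remark. Let $F_t:(C\otimes Q,\partial_t)\ra(\Omega(M)\otimes Q,d_A)$ be a smooth family of injective quasi-isomorphisms, and suppose that
\begin{equation}\label{eqn:variation}
\dot F=FY+d_A\sigma+\sigma\partial_t
\end{equation}
with $Y\equiv0$ modulo $J$. Then $\frac{d}{dt}\ell(\int_AF_t)=\str Y$. Indeed, differentiating $d_AF=F\partial_t$ gives $\dot\partial_t=\partial_tY-Y\partial_t$. The solution of $\dot U=-YU$, $U_0=\Id$, is therefore a chain map from $\partial_0$ to $\partial_t$, and $F_tU_t$ is homotopic to $F_0$.

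\emph{Step 1: $\rho$ does not depend on the datum.} Consider a path of data with
$$
\tfrac{d}{dt}i=d\nu+\nu\partial,\qquad\dot p=\partial\mu+\mu d,\qquad\dot h=[d,\xi]+\nu p+i\mu,
$$
where $\xi$ is a regular kernel and $\mu$ is given by integration against smooth forms. The derivative of $i_A$ is $R(d\nu+\nu\partial+\dot h\theta i)$. By the first two identities of Lemma \ref{lem:transfer} it has the form (\ref{eqn:variation}), with
$$
\sigma=R(\nu+\xi\theta i),\qquad Y=\mu\theta i-p\theta\nu-p\theta\xi\theta i.
$$
On the other hand $\dot w=\Str(\dot h\theta)$, since the extra term $\Str(\dot hA)$ lies in $\fg$. By Lemmas \ref{lem:trace} and \ref{lem:transfer},
$$
\dot w=\Str(\xi\theta ip\theta)+\Str(\nu p\theta)+\Str(i\mu\theta)=\str Y.
$$
So $\rho$ is constant along such paths.

Given a datum, write $C=H\oplus C'$ with $C'$ acyclic, and choose $\zeta$ so that $\Id+[\partial,\zeta]$ is the projection onto $H$. The path with constant $\mu=\zeta p$ and $\nu=\xi=0$ leads to a datum in which $p$ takes values in $H$. Then $H\otimes Q$ is a subcomplex of $C_A$, and the differential of the quotient is real. Hence we may replace $C$ by $H$ without changing $\rho$.

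For two data on $H$, in which $i$ induces the identity, the maps $i$ differ by some $d\nu$ and the maps $p$ by some $\mu d$. A path therefore makes $i$ and $p$ agree. The propagators then differ by a closed regular kernel. By the K\"unneth formula it equals $[d,\xi]+i\zeta p$ for some $\zeta:H\ra H$, and a last path, with $\mu=\zeta p$, joins the two data.

\emph{Step 2: $\rho$ is gauge invariant.} Let $u\in\Omega^0(M)\otimes\fg$ and $d_{A_t}=e^{tu}d_Ae^{-tu}$. The maps $\int_{A_t}$ and $\int_Ae^{-tu}$ differ by a diagonal matrix with entries in $G$. Dropping the index $t$, we have $\dot A=-[d_A,u]$ and
$$
e^{tu}\tfrac{d}{dt}(e^{-tu}i_A)=-ui_A+h_A\dot Ai_A=-i_A(p_Aui_A)+d_A(h_Aui_A)+(h_Aui_A)\partial_A.
$$
Thus the torsion has derivative $-\str(p_Aui_A)$. Now $\Str[d_A,h_Au]=0$ in $\bar Q$. This follows from cyclicity and Lemma \ref{lem:trace}, except for the term $\Str[d,hu]$, which lies in $\fg$. Hence also
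$$
\dot w=-\Str(h_A[d_A,u])=-\Str([d_A,h_A]u)=-\str(p_Aui_A).
$$

\emph{Step 3: $\rho$ is local.} Suppose that $M$ and $M'$ have a compact codimension zero submanifold in common, with its metric, and that $A$ is supported in the interior of this submanifold. We claim that $\rho$ is the same for $M$ and $M'$.

Choose triangulations of mesh $\varepsilon$ agreeing on the common part. Let $C$ be the real simplicial cochains, and $i$ the Whitney map of a smooth partition of unity subordinate to the open stars, so that $\int i=\Id$ and $i(1)=1$, see \cite[Chapter 6]{ST}. Take $h_0$ and $T$ as in 2.2, supported within distance $\varepsilon$ of the diagonal, and let $p=\int T$. We make the same choices for $M$ and $M'$ on a fixed neighbourhood $O$ of the support of $A$.

The smooth kernel $ip-T$ is a closed $n$-form, supported in a tube of radius a constant times $\varepsilon$ around the diagonal. Its fibre integral is $(ip-T)(1)=0$. By the Thom isomorphism it has a primitive $\kappa$ supported in the tube, and $h=h_0+\kappa$ completes a datum. Over $O$, the primitives for $M$ and $M'$ differ by a closed $(n-1)$-form with compact vertical support. It is exact, again by the Thom isomorphism. Cutting off a primitive of it, we make the two propagators agree over a smaller fixed neighbourhood of the support of $A$.

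For these data $U=\int_Ai_A$ is the identity modulo $J$, so $\rho=\str\log U-w(A)$. The entries of $U-\Id$ vanish away from the support of $A$. As $J$ is nilpotent, both terms of $\rho$ involve a bounded number of operators, each moving supports by at most a constant times $\varepsilon$. For small $\varepsilon$ they therefore only depend on the data near the support of $A$. This proves the claim.

\emph{Step 4: $\rho=0$.} Pull the flat $G$-bundle back to $M\times[0,1]$. A handle decomposition gives a sequence of closed oriented hypersurfaces, leading from $M\sqcup-M$ to the empty manifold, of which any two consecutive ones agree outside a disc. Since $G$ is contractible, a flat trivialization near the disc extends to a smooth trivialization of the whole bundle. In it, the connection form vanishes near the disc. Extend the metric from each hypersurface to the next. By Steps 2 and 3, $\rho$ is the same for all of them, and hence zero. Finally, $\rho$ is additive under disjoint union, and it does not depend on the orientation. Indeed, reversing the orientation while keeping the operators changes the sign of each of the $m$ kernels in $\Str(hA)^m$, and multiplies the orientation of $M[m]$ by $(-1)^m$. Thus $2\rho=0$.
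\end{proof}

\subsection{Cycles of graphs with loops}\hspace{1pt}

Let $M$ be connected, with a symmetric datum. We give a connected $\emptyset$-graph with $g$ loops and $m$ legs the \emph{weight} $3g-2+m$. For $g\geq1$, let $\cC^g_q$ be spanned by such graphs of weight at most $q$. It has a differential $\delta$, which contracts an edge, or cuts off a tree and applies $Z_M$ to it.

Let $x_1,\ldots,x_b$ be a basis of $H^1$, and $X_1,\ldots,X_b$ non-commuting variables of degree zero. With the notation of the example in 2.3, the equations
$$
\bA=\sum_ji(x_j)X_j+h(\bA^2),\qquad\br=p(\bA^2)
$$
define a sum $\bA$ over binary trees, and an element $\br$ of $H^2\otimes\R\langle\!\langle X\rangle\!\rangle$. Since $\bA^2=\frac12[\bA,\bA]$, the coefficients of both are Lie series. The curvature $\bF=d\bA+\bA^2$ satisfies
\begin{equation}\label{eqn:curvature}
\bF=i\br-h(\bF\bA-\bA\bF).
\end{equation}
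Let $Q_q$ be the quotient of $\R\langle\!\langle X\rangle\!\rangle$ by the ideal generated by the components of $\br$ and the monomials of length $q$, and let $\fg$ be the image of the Lie series. By (\ref{eqn:curvature}), $A=I(\bA)$ is flat over $Q_q$.

\begin{definition}
Let $\lambda$ be a cyclically invariant functional on monomials in the $X_j$, supported in lengths $2,\ldots,q-1$. We set
$$
W_\lambda=\lambda\Big(\sum_{m\geq2}\frac1m\Str(h\bA)^m\Big)\in\cC^1_q.
$$
\end{definition}

If $\lambda$ factors through $\bar Q_q$, then $Z_M(W_\lambda)=\lambda(w(A))$.

\begin{proposition}\label{prop:cycles}
Let $n\geq4$. Then $H^0(\cC^g_q)=0$ for $g\geq2$, and $H^0(\cC^1_q)$ is spanned by the $W_\lambda$ for which $\lambda$ factors through $\bar Q_q$.
\end{proposition}
\begin{proof}
Cutting a tree off a stable graph leaves a leg of degree at least two, so the stable graphs form a subcomplex. Filtering by the number of legs reduces $\delta$ to $d_0$. Graphs with $(g,m)=(1,0)$ have negative degree, so by Lemma \ref{lem:stable} each class of degree zero has a stable representative. The degree of a connected graph can be written as
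$$
(n-3)(g-1)+\sum_{\text{vertices}}(\text{valence}-3)+\sum_{\text{legs}}(|\alpha|-1).
$$
This proves the first claim. For $g=1$ it shows that a stable cycle $z$ of degree zero consists of trivalent graphs with legs in $H^1$.

Call a graph a \emph{wheel} if all its edges lie on the loop. For $\alpha_1,\ldots,\alpha_m$ of degree one, reflecting a wheel gives
\begin{equation}\label{eqn:reflection}
\Str(h\alpha_0h\alpha_1\cdots h\alpha_m)=(-1)^{n+m}\Str(h\alpha_0h\alpha_m\cdots h\alpha_1).
\end{equation}
To find the sign, note that $h$ and the $\alpha_j$ are self-adjoint, and that taking adjoints multiplies $\Str$ by $(-1)^n$. Let $\iota$ be the anti-automorphism with $\iota X_j=-X_j$. By (\ref{eqn:reflection}) there is a $\lambda$ with $\lambda\iota=(-1)^{n+1}\lambda$, such that $z-W_\lambda$ contains no wheels.

The edges of the loop are not cut by $\delta$, so $\delta$ acts on $h\bA$ by $-\bA+h\bA^2-h\bF$. The contributions of the first two terms cancel in pairs, and up to an overall sign
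\begin{equation}\label{eqn:deltaW}
\delta W_\lambda=\lambda\Big(\sum_{m\geq1}\Str\big(h\bF(h\bA)^m\big)\Big).
\end{equation}
By (\ref{eqn:curvature}), all these graphs are trivalent. Hence $\delta(z-W_\lambda)$ contains no four-valent vertices.

Suppose $z-W_\lambda\neq0$, and let $z'$ be its part with the longest loop, of length $l$. The part of $\delta(z-W_\lambda)$ having a loop of length $l$ through a four-valent vertex comes from $z'$ alone, by contracting an edge which leaves the loop. Expand this vertex again, so as to separate the loop from the two other half-edges. We get back each graph of $z'$, multiplied by its number of edges leaving the loop. These numbers are positive, which is a contradiction. Thus $z=W_\lambda$.

The wheels in (\ref{eqn:deltaW}) have the coefficients $\lambda(rX_{j_1}\cdots X_{j_m})$, $m\geq1$, where $r$ is a component of $\br$. Since $\iota r=-r$, reversing $j_1,\ldots,j_m$ multiplies this number by $(-1)^{n+m}$. So the terms identified by (\ref{eqn:reflection}) do not cancel, and $\delta z=0$ forces all the coefficients to vanish. Also $\lambda(r)=0$, as $r$ is a sum of commutators. Hence $\lambda$ factors through $\bar Q_q$. Conversely, for such $\lambda$, (\ref{eqn:curvature}) and (\ref{eqn:deltaW}) show that $W_\lambda$ is a cycle.
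\end{proof}

\subsection{Invariance over the reals}\hspace{1pt}

Let $f:M\ra N$ be a smooth map of degree one between closed connected oriented $n$-manifolds, inducing an isomorphism on real cohomology. For flat $A$ on $N$ it induces a homotopy equivalence $f^*:C(K_N;A)\ra C(K_M;f^*A)$.

\begin{definition}
We say that $f$ is \emph{unipotently simple} if $\ell(f^*)=0$ for all $Q$, $\fg$ and $A$.
\end{definition}

\begin{example}
Every homotopy equivalence of degree one is unipotently simple. Indeed, the holonomy group $\Gamma\subset G$ of $A$ is finitely generated, torsion-free and nilpotent. The torsion of $f^*$ comes from the Whitehead group of $\Gamma$, and this vanishes for every torsion-free polycyclic group by the theorem of Farrell and Hsiang \cite{FH}.
\end{example}

Fix a symmetric datum $(H,i,p,h)$ on $N$. Identify $H(M)$ with $H$ by $f^*$, and choose a symmetric datum $(H,i',p',h')$ on $M$ with $i'=f^*i$. As $f^*$ preserves the pairing of forms, it is injective and $p'f^*=p$. Both $Z_M$ and $Z_N$ are augmentations of $\cV$, and they agree on trees with at most two legs.

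\begin{lemma}\label{lem:match}
Let $n\geq 4$, and let $D\subset\Omega(N)$ be finite dimensional. There is a symmetric datum $(H,i',p',h'')$ on $M$ with $h''f^*=f^*h$ on $D$. Its augmentation is homotopic to $Z_M$, by a homotopy which is constant on trees with at most two legs.
\end{lemma}
\begin{proof}
Enlarge $D$ to a finite dimensional subcomplex containing $iH$. By adding primitives, we may assume that its inclusion is a quasi-isomorphism. Write $B=\Omega(M)$. Pairing with $f^*D$ is a surjective quasi-isomorphism $r$ from $B$ to the shifted dual $D^\vee$, so it has a section $s$ which is a chain map.

The restriction of $f^*h-h'f^*$ to $D$ is a cycle $e\in B\otimes D^\vee$. Let $\dagger$ be the signed exchange of factors corresponding to adjoints. The element $(r\otimes\Id)e$ is fixed by $\dagger$, since $h$ and $h'$ are self-adjoint. Hence
$$
\kappa=(\Id\otimes s)e+((\Id\otimes s)e)^\dagger-(sr\otimes s)e\in B\otimes B
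$$
is closed and self-adjoint, and $(\Id\otimes r)\kappa=e$. Put $h''=h'+\kappa$. Then $h''f^*=f^*h$ on $D$, and in particular $h''i'=0$.

It follows that $\kappa$ lies in the acyclic complex $\ker p'\otimes\ker p'$, where it has a self-adjoint primitive $\xi$. Integrate graphs using the form $h'+d(t\xi)$ on $M[2]\times[0,1]$. As $n+1<2n-2$, Lemma \ref{lem:faces} applies over $M\times[0,1]$, and we get a morphism $\cV\ra\R[t,dt]$. It is constant on the stated trees, since $h'$, $\kappa$ and $\xi$ vanish on $i'H$.
\end{proof}

\begin{proposition}\label{prop:real}
If $n\geq4$ and $f$ is unipotently simple, then $\Omega(\Conf_S(N))$ and $\Omega(\Conf_S(M))$ are equivalent. The equivalence is natural in $S$, and induces $f^*$ when $S$ is a point.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:model} and Lemma \ref{lem:homotopy} it is enough to show that $Z_M$ is homotopic to $Z_N$. The differential of $\cV$ is at most quadratic in the connected graphs. Expanding it around $Z_N$ makes the functionals on connected graphs, shifted by one, a dg Lie algebra. Its Maurer--Cartan elements are the differences $Z-Z_N$, for $Z$ an augmentation.

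Let $F^a$ consist of the functionals supported in weights $\geq a$. When an edge is cut, the sum of the weights of the pieces is at most the original weight, so $[F^a,F^b]\subset F^{a+b}$. The only graph of negative weight on which $Z_N$ is non-zero is a vertex with one leg in $H^n$, of weight $-1$. When it is cut off, one of the two new legs is erased. Hence the differential preserves each $F^a$.

Thus $\fL=F^1$ is a complete dg Lie algebra. It contains $Z_M-Z_N$, since the graphs of weight $\leq0$ are the trees with at most two legs. The quotients $\fL_q=\fL/F^{q+1}$ are nilpotent. They are finite dimensional in each degree, as a connected graph has degree $(n-1)(g-1)-V+\sum|\alpha|$. Recall that in a complete dg Lie algebra, Maurer--Cartan elements are homotopic if and only if they are gauge equivalent.

Fix $q\geq2$. We claim that $Z_M-Z_N$ is gauge equivalent to zero in $\fL_q$. By Lemma \ref{lem:match} we may assume that $f^*$ intertwines the two propagators on all forms built from $iH$ by a given, sufficiently large, number of products and applications of $h$. Then $Z_M=Z_N$ on the trees of weight at most $q$, since up to linear combinations there are finitely many of degree zero. Likewise, let $A$ be the flat form over $Q_q$ constructed in 3.2 for $N$. Then the corresponding form for $M$ is $f^*A$, and $i'_{f^*A}=f^*i_A$. By Theorem \ref{thm:torsion},
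$$
w(f^*A)=\ell\Big(\int_{f^*A}f^*i_A\Big)=\ell(f^*)+\ell\Big(\int_Ai_A\Big)=w(A).
$$
Hence $Z_M(W_\lambda)=Z_N(W_\lambda)$ whenever $\lambda$ factors through $\bar Q_q$.

Now filter $\fL_q$ by the number of loops, which the bracket adds. For $g\geq1$ the graded pieces are dual to the complexes $\cC^g_q$. Suppose that a Maurer--Cartan element is supported on graphs with at least $g\geq1$ loops. Its leading term is a cocycle. If this vanishes on $H^0(\cC^g_q)$ it is a coboundary, and a gauge transformation removes it. By Proposition \ref{prop:cycles}, this applies to $Z_M-Z_N$ for $g=1$, and then successively for each $g\geq2$. This proves the claim.

The gauge transformations of $\fL_q$ taking $Z_M-Z_N$ to zero thus form a coset of the stabilizer of zero, which is the exponential of a finite dimensional Lie algebra. For $q'\geq q$ the images of the cosets for $\fL_{q'}$ form a decreasing sequence of cosets of connected subgroups, so they stabilize. The inverse limit is therefore non-empty, and $Z_M-Z_N$ is gauge equivalent to zero in $\fL$.
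\end{proof}

\subsection{Invariance over the rationals}\hspace{1pt}

\begin{definition}
Let $E$ and $E'$ be finite dimensional graded vector spaces over $\Q$. An isomorphism $E\otimes\R\ra E'\otimes\R$ is \emph{triangular} if it takes some rational filtration onto a rational filtration, and is rational on the graded pieces.
\end{definition}

This property passes to sums and tensor products. If an isomorphism takes a rational subspace onto a rational subspace, it is triangular if and only if the maps on the subspace and on the quotient are. The next lemma is a version of Sullivan's descent argument \cite[\S12]{Su}.

\begin{lemma}\label{lem:descent}
Let two commutative dg algebras over $\Q$ have connected and finite dimensional cohomology. If there is an equivalence between them over $\R$ which is triangular on cohomology, then they are equivalent over $\Q$.
\end{lemma}
\begin{proof}
Pass to minimal Sullivan models, and transfer their augmentation ideals to minimal $C_\infty$-structures on the reduced cohomologies. Over $\Q$ or $\R$, an isomorphism of cohomologies is induced by an equivalence if and only if it is the linear part of a $C_\infty$-isomorphism \cite[Chapters 10 and 11]{LV}.

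Let $T_m$ be the affine $\Q$-scheme of $C_\infty$-isomorphisms truncated at arity $m$, whose linear part respects the given filtrations and induces the given maps on graded pieces. It has a real point, so it is a torsor under a unipotent algebraic group. For $m'\geq m$ the images of the $T_{m'}$ in $T_m$ are torsors under closed subgroups, and they stabilize to some $T'_m$. The maps $T'_{m+1}\ra T'_m$ are surjective, and their fibres are again torsors under unipotent groups. In characteristic zero such a torsor has a rational point. We may therefore choose compatible rational points of the $T'_m$ by induction.
\end{proof}

\begin{thm}\label{thm:main}
Let $M$ and $N$ be closed connected orientable manifolds of dimension $n\geq4$. Assume that they are homotopy equivalent or, more generally, that there is a unipotently simple map $M\ra N$. Then $\Conf_k(M)$ and $\Conf_k(N)$ have the same rational homotopy type for every $k$. The same holds for the unordered configuration spaces.
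\end{thm}
\begin{proof}
A homotopy equivalence may be taken smooth, and of degree one for suitable orientations, so it is unipotently simple. We show by induction that the equivalence of Proposition \ref{prop:real} is triangular on cohomology. For one point it induces $f^*$, which is rational.

Let $S'=S\sqcup\{0\}$. By naturality, the equivalence induces an isomorphism between the long exact sequence of the pair $(\Conf_S(N)\times N,\Conf_{S'}(N))$ and the one for $M$, compatible with multiplication by $H(\Conf_S)$. If $S$ is a point, the relative cohomology in degree $n$ is spanned by the Thom class, whose image in $H\otimes H$ is the diagonal class. The latter is non-zero and preserved by $f^*$, so the Thom class is preserved. For general $S$, the relative cohomology is the free $H(\Conf_S)$-module on the pullbacks of the Thom class, one for each element of $S$. By induction the isomorphism is triangular on this module and on $H(\Conf_S)\otimes H$. By exactness it is triangular on $H(\Conf_{S'})$.

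Now apply Lemma \ref{lem:descent}. For the unordered spaces, take invariants of the symmetric group first.
\end{proof}

\subsection{Manifolds of the same rational homotopy type}\hspace{1pt}

Let $n\geq3$. Choose $B\in SL_{n-1}(\mathbb Z)$ with positive eigenvalues $z_1,\ldots,z_{n-1}$, such that the products $z_P=\prod_{j\in P}z_j$ are distinct, except that the empty and the full product are both $1$. For instance, take multiplication by the square of a unit in a totally real field of degree $n-1$. By Dirichlet's theorem the logarithms of such squares form a lattice in the hyperplane of sum zero, and we only have to avoid finitely many proper subspaces.

Let $M_B$ be the mapping torus of $B$ acting on the $(n-1)$-torus, and let $M$ be either $M_B$ or $S^1\times S^{n-1}$. Let $x$ be the pullback of the unit length form of the circle, and $y$ a closed $(n-1)$-form with $\int xy=1$. Then $1,x,y,xy$ span a subalgebra $iH$ whose inclusion in $\Omega(M)$ is a quasi-isomorphism. The same works for rational polynomial forms, so the two manifolds have the same rational homotopy type.

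\begin{thm}\label{thm:counter}
For every $n\geq3$ and $k\geq2$, the spaces $\Conf_k(M_B)$ and $\Conf_k(S^1\times S^{n-1})$ have different real homotopy types.
\end{thm}

The proof uses the boundary value of a twisted propagator. In dimension three, its relation to the Alexander polynomial was found by Lescop \cite{Le}.

\begin{proof}
For a commutative dg algebra $E$ and a non-zero class $c\in H^1(E)$, let
$$
H_c(E)=H(E[[s]],d+sc)[s^{-1}].
$$
For $\psi\in H_c(E)$, the product $\psi(s)\psi(t)$ is a class of $(E[[s,t]],d+(s+t)c)$, with scalars extended to the fraction field of $\R[[s,t]]$. Changing the representative of $c$ by $de$ multiplies cocycles by $\exp(-se)$, which respects these products. The following property therefore depends only on the equivalence class of $E$:
\begin{enumerate}
\item[$(*)$] for all $c\neq0$ and $\psi\in H^{n-1}_c(E)$ there are $u\in\R((s))$ and $\chi\in H^{2n-2}_c(E)$ with $\psi(s)\psi(t)=u(s)u(t)\chi(s+t)$.
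\end{enumerate}

Consider first $E=\Omega(M[2])$, and $c=x_1-x_2$, the difference of the two pullbacks of $x$. Since $H_c(\Omega(M\times M))=0$, the Gysin sequence shows that integration over the fibres of $UM$ is an isomorphism $H^j_c(E)\ra H^{j-n+1}((s))$.

Extend $i$ to a symmetric datum and let $A=sx$. On regular kernels $[d_A,\cdot\,]$ is the differential $d+sc$, which is acyclic over $\R((s))$. The kernel $[d_A,h]+\Id=ip+[A,h]$ is regular and closed. Hence there is a Laurent series $\kappa$ of regular kernels such that $\psi=h+\kappa$ satisfies $[d_A,\psi]=-\Id$. As a form, $\psi$ is a cocycle spanning $H_c^{n-1}(E)$. Put $\beta(s)=\Str(\kappa x)$. Restrict $\psi(s)\psi(t)$ to $UM$, integrate over the fibres and pair with $x$. The square of the boundary value of $h$ contributes nothing, by Lemma \ref{lem:faces}, and we get $\pm(\beta(s)-(-1)^n\beta(t))$. So for this $c$ the condition in $(*)$ says that
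\begin{equation}\label{eqn:functional}
\beta(s)-(-1)^n\beta(t)=u(s)u(t)v(s+t)
\end{equation}
for some $u,v\in\R((s))$.

We now compute $\beta$. As $iH$ is a subalgebra, $i_A=i$, $p_A=p$ and $\partial_A=sx$. Let $\zeta=-s^{-1}\partial/\partial x$ on $H$, so that $[\partial_A,\zeta]=-\Id$. Then $\psi'=h_A+i\zeta p$ also satisfies $[d_A,\psi']=-\Id$. By Lemma \ref{lem:trace},
$$
0=\Str[d_A,\psi'\psi x]=\Str((\psi'-\psi)x),\qquad\text{that is,}\qquad\beta=\frac{dw}{ds}+\str(\zeta x).
$$
In particular $\beta$ has no constant term. The last term is the logarithmic derivative of the torsion of the acyclic complex $(H((s)),\partial_A)$. Apply Theorem \ref{thm:torsion} to the truncations of $\R[[s]]$, with $\fg=\R s$. By multiplicativity of torsion, $\beta$ is up to a constant the logarithmic derivative of the torsion of $C(K;A)$ over $\R((s))$. For a mapping torus this torsion is the alternating product of the characteristic polynomials of the monodromy on the cohomology of the fibre, evaluated at $e^{\pm s}$ \cite{Mi2}.

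For $S^1\times S^{n-1}$ we find $\beta=0$ if $n$ is even, and $\beta=\pm\coth(s/2)$ if $n$ is odd. Then (\ref{eqn:functional}) holds, since
$$
\coth\frac s2+\coth\frac t2=\frac{\sinh((s+t)/2)}{\sinh(s/2)\sinh(t/2)}.
$$
For $M_B$ we find
$$
\beta(s)=\pm\sum_P(-1)^{|P|}\frac{z_Pe^s}{z_Pe^s-1}+\text{constant},
$$
a meromorphic function which has a simple pole of residue $\pm1$. Suppose (\ref{eqn:functional}) holds. For $n$ even, one side is antisymmetric and the other symmetric, so $\beta$ is constant, which is false. For $n$ odd, $\beta(t)=a/t+bt+\cdots$ with $a=\pm2$. Applying $(\partial_s-\partial_t)\log$ to (\ref{eqn:functional}) gives
$$
\frac{\beta'(s)-\beta'(t)}{\beta(s)+\beta(t)}=\frac{u'(s)}{u(s)}-\frac{u'(t)}{u(t)}.
$$
In $\R((s))((t))$, the coefficient of $t$ on the left is $(a\beta'(s)+\beta(s)^2-2ab)/a^2$. Hence $a\beta'+\beta^2$ is constant, and every simple pole of $\beta$ has residue $a$. This is again false.

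Finally, let $k\geq2$ be arbitrary. We have $H^1(\Conf_k(M))=H^1(M^k)$, and $H_c(\Omega(M^k))=0$ for $c\neq0$. By the Thom isomorphism, $H_c^{n-1}$ of $\Conf_k(M)$ is the sum of the twisted groups $H^0$ of the diagonals of codimension $n$. It vanishes unless $c$ is a multiple of some $x_j-x_l$, and it is then spanned by the pullback of $\psi$, with $s$ rescaled. Hence $(*)$ holds for $\Conf_k(S^1\times S^{n-1})$. The manifold $M_B$ has a nowhere vanishing vector field, so $\Conf_k(M_B)\ra\Conf_2(M_B)$ has a section. Pulling back along it, $(*)$ for $\Conf_k(M_B)$ would imply (\ref{eqn:functional}). Thus $(*)$ fails for $\Conf_k(M_B)$.
\end{proof}

\end{document}
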